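\documentclass{amsart}
\usepackage{amsfonts, amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prob}[thm]{Problem}
\newtheorem{fac}[thm]{Fact}

\numberwithin{equation}{section}

\newcommand{\f}{\mathbb F}
\newcommand{\C}{\mathcal C}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\E}{\mathbb E}

\begin{document}

\title[Proof of a conjecture on directions]{Proof of a conjecture on directions in affine planes of prime order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime, let $S$ be a set of $p$ points of $\f_p^2$, and let $M$ be the number of directions that $S$ does not determine. When $S$ is the graph of $f\in\f_p[X]$, there are exactly $M-1$ elements $c\in\f_p$ for which $f(X)+cX$ permutes $\f_p$. The sets with $M$ larger than about $p/3$ are known from the work of R\'edei, Megyesi, Lov\'asz, Schrijver, G\'acs and Ball. Ball and G\'acs conjectured in 2009 that the vanishing power sums of $S$ force it onto an algebraic curve of degree about $p/M$.

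We prove this conjecture and go on to determine the structure of $S$ whenever $M\ge 2p^{7/8}$. Either $S$ is a line, or it lies on at most $(p-1)/M$ concurrent lines and is described on each of them by multiplicative characters of order at most $(p-1)/M$. For every fixed $\varepsilon>0$ this classifies the sets that determine at most $(1-\varepsilon)p$ directions.
\end{abstract}

\maketitle

\section{Introduction}

In this paper $p$ is an odd prime, $\f_p$ is the field with $p$ elements, and $K$ is its algebraic closure. A {\it direction} of the affine plane $\f_p^2$ is one of the $p+1$ rational points of the line at infinity $\ell_\infty$. A set $S\subset\f_p^2$ {\it determines} a direction if some line with that direction contains two points of $S$. We always assume that $|S|=p$. Thus a direction is not determined if and only if every line with that direction contains exactly one point of $S$. We write $U(S)$ for the set of these directions, and we put
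\[
M(S)=|U(S)|,\qquad N(S)=p+1-M(S).
\]

R\'edei's direction problem \cite{Redei} asks for the sets $S$ with $N(S)$ small. It has two other familiar forms. First, if $M(S)\ge1$, then in suitable coordinates $S$ is the graph of a polynomial $f\in\f_p[X]$, and the slope $-c$ is not determined if and only if $f(X)+cX$ is a {\it permutation polynomial} (PP) of $\f_p$. So one is asking which polynomials have many PPs among their linear perturbations. Second, $S$ together with the directions it determines meets every line of the projective plane. So one is asking for the small blocking sets of R\'edei type.

Apart from lines, the standard examples come from multiplicative subgroups. For $m\mid p-1$, let $H_m$ be the subgroup of index $m$ in $\f_p^*$. Let $r\ge2$, let $v_1,\dots,v_r\in\f_p^2$ be pairwise linearly independent, and let $A_1,\dots,A_r$ be nonempty unions of cosets of $H_m$ with $\sum_i|A_i|=p-1$. We call a translate of
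\begin{equation}\label{E1.1}
\{0\}\cup A_1v_1\cup\dots\cup A_rv_r
\end{equation}
a {\it Megyesi set of type $(r,m)$}. The case $r=2$ is due to Megyesi (see \cite{Redei}), and sets on more lines were studied by Harrach and Mengy\'an \cite{HM}. For fixed $r$ and $m$, such a set can miss a positive proportion of all directions.

By Hermite's criterion, a large value of $M(S)$ makes many power sums of $S$ vanish. Ball and G\'acs \cite{BG} proposed that this alone has a geometric consequence.

\begin{conj}\label{C1.1}
Let $t\ge2$ and $1\le n\le p-2$ be integers such that
\[
n>\frac{p-1}t+t-3\ \text{ if $n$ is even},\qquad n>\frac{p-3}t+t-2\ \text{ if $n$ is odd}.
\]
Let $f\in\f_p[X]$, and suppose that for $1\le i\le n$ the reduction of $f^i$ modulo $X^p-X$ has degree at most $p-2-n+i$. Then the graph of $f$ lies on an algebraic curve of degree $t-1$.
\end{conj}

The conjecture is only a first step toward a classification. For instance, the graph of $X^3$ satisfies the degree conditions with $n$ close to $p/3$, although it misses at most two directions. The larger question is the following.

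\begin{prob}\label{P1.2}
Given $\varepsilon>0$, describe all sets $S$ with $M(S)\ge\varepsilon p$. Is each of them a line or a Megyesi set whose type is bounded in terms of $\varepsilon$?
\end{prob}

We prove Conjecture~\ref{C1.1} and answer Problem~\ref{P1.2} in the affirmative. The structure theorem remains valid for $\varepsilon$ as small as $2p^{-1/8}$.

Our starting point is the same as in the proof of the conjecture on monomial graphs by Hou, Lappano and Lazebnik \cite{HLL}. They convert a permutation property into a family of vanishing power sums. They then choose exponents for which a single term survives, and they move exponents within a cyclotomic class to make the best use of each relation. Our polynomial $f$ is arbitrary, so we choose a test polynomial instead of an exponent, in such a way that a single component of a curve survives. In the last step we move an exponent within its Galois class until the power sum has too small a degree to vanish $M(S)$ times. Power sums have, of course, been part of the direction problem since \cite{Redei} and \cite{LS}.

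Section~2 recalls what was known and lists our results. Section~3 contains the two facts about power sums on which everything rests, and Section~4 proves Conjecture~\ref{C1.1}. In Section~5 we show that the curve through $S$ splits into lines, and in Section~6 that these lines are concurrent. The solution of Problem~\ref{P1.2} is completed in Section~7.

We use two forms of Weil's theorem. All multiplicative characters, the trivial one included, are extended by $\chi(0)=0$.

\begin{fac}[{\cite[Chapter~II]{Schmidt}}]\label{F1.3}
Let $o_1,\dots,o_k\in\f_p$ be distinct. Let $\chi_1,\dots,\chi_k$ be multiplicative characters and $\psi$ an additive character of $\f_p$, and suppose that these $k+1$ characters are not all trivial. Then
\[
\Bigl|\sum_{a\in\f_p}\psi(a)\chi_1(a-o_1)\cdots\chi_k(a-o_k)\Bigr|\le k\sqrt p.
\]
\end{fac}

\begin{fac}[\cite{AP}]\label{F1.4}
A geometrically integral projective curve over $\f_p$ of arithmetic genus $\pi$ has between $p+1-2\pi\sqrt p$ and $p+1+2\pi\sqrt p$ rational points.
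\end{fac}

\section{The Direction Problem: Prior Status and New Contributions}

\subsection{Prior Status of Problem~\ref{P1.2}}\

The first two gaps in the values of $N(S)$ are known.

\begin{thm}\label{T2.1}
Suppose that $S$ is not a line.
\begin{itemize}
\item[(i)] {\rm(R\'edei and Megyesi \cite{Redei})} $N(S)\ge(p+3)/2$.
\item[(ii)] {\rm(Lov\'asz and Schrijver \cite{LS})} If $N(S)=(p+3)/2$, then $S$ is affinely equivalent to the graph of $X^{(p+1)/2}$.
\item[(iii)] {\rm(G\'acs \cite{Gacs})} If $N(S)>(p+3)/2$, then $N(S)\ge\lfloor 2(p-1)/3\rfloor+1$.
\end{itemize}
\end{thm}

To our knowledge, Problem~\ref{P1.2} was open for every $\varepsilon<1/3$. Megyesi sets on three lines can have $M(S)=2p/9+O(\sqrt p)$; see \cite{HM}, where the constant $2/9$ appears as the limit of the construction on more than two lines. For fields of prime power order $q$, the sets that determine at most about $q/2$ directions are described in \cite{BBBSS} and \cite{Ball}. An analogue over residue rings is considered in \cite{Bhunia}.

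\subsection{Prior Status of Conjecture~\ref{C1.1}}\

Ball and G\'acs \cite{BG} proved the conjecture for $t=2$ and $t=3$, which gave new proofs of the results of \cite{LS} and \cite{Gacs}. For general $t$ they showed that each line contains at most $t-1$ or at least $n+4-t$ points of the graph. They also obtained the conclusion under the extra assumption that there are $t-1$ lines with at least $t$ points each.

\subsection{Contributions of the Present Paper}\

Write $M=M(S)$ and suppose that $S$ is not a line.
\begin{itemize}
\item Conjecture~\ref{C1.1} holds for all $t$ and $p$ (Theorem~\ref{T4.3}).
\item If $M\ge2p^{7/8}$ and $D=\lfloor(p-1)/M\rfloor$, then $S$ is a Megyesi set of type $(r,m)$ with $r\le D$ and $m\mid\operatorname{lcm}(1,\dots,D)$. Only characters of order at most $D$ are needed to describe the sets $A_i$ (Theorem~\ref{T7.2}). Corollary~\ref{C7.3} states this in terms of PPs.
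\item If $M\ge\varepsilon p$, then $M=\delta p+O_\varepsilon(\sqrt p)$, where $\delta$ belongs to a finite set of rational numbers depending only on $\varepsilon$ (Corollary~\ref{C7.5}).
\item For $p\ge10^8$, all sets with $M>(p-1)/5$ are listed. The possible values of $M$ are $(p-1)/2$, $(p-1)/3$, $(p-1)/4$ and $2p/9+O(\sqrt p)$ (Corollary~\ref{C7.6}).
\end{itemize}

For the first item, the main point is to recognize the hypothesis as a Cayley--Bacharach condition, after which a known bound from the geometry of plane point sets applies. The remaining items need new arguments.

\section{Power Sums of $S$}

A nonzero linear form $\lambda$ on $\f_p^2$ corresponds to the direction of its kernel. This direction lies in $U(S)$ if and only if $\lambda$ maps $S$ bijectively onto $\f_p$. We then say that $\lambda$ {\it belongs to} $U(S)$.

\begin{lem}\label{L3.1}
If $S$ is not a line, then $\sum_{P\in S}h(P)=0$ for every $h\in K[X,Y]$ of degree at most $M(S)-1$.
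\end{lem}

\begin{proof}
Since $S$ determines at least three directions, $M(S)\le p-2$. Let $0\le k\le M(S)-1$, and consider the binary form
\[
\sum_{(x,y)\in S}(ax+by)^k=\sum_i\binom ki\Bigl(\sum_{(x,y)\in S}x^iy^{k-i}\Bigr)a^ib^{k-i}
\]
in $a$ and $b$. If $aX+bY$ belongs to $U(S)$, its value is $\sum_{z\in\f_p}z^k=0$. The form has degree $k$ and more than $k$ projective zeros, so it is zero. As $k<p$, none of the binomial coefficients vanishes in $\f_p$.
\end{proof}

\begin{lem}\label{L3.2}
Let $v_1,\dots,v_r\in\f_p^2$ be pairwise linearly independent, let $c_1,\dots,c_r\in\f_p$ be not all zero, and let $r-1\le k\le p-1$. Then at most $k$ pairwise nonproportional nonzero linear forms $\lambda$ satisfy $\sum_ic_i\lambda(v_i)^k=0$.
\end{lem}

\begin{proof}
Otherwise the argument of Lemma~\ref{L3.1} gives $\sum_ic_ih(v_i)=0$ for all binary forms $h$ of degree $k$. Suppose that $c_1\ne0$. Since $k\ge r-1$, we can choose $h$ to vanish at $v_2,\dots,v_r$ but not at $v_1$. This leaves a single nonzero term.
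\end{proof}

\section{Proof of Conjecture~\ref{C1.1}}

Proposition~\ref{P4.2} below is known over $\mathbb C$, where it was obtained by Lopez and Pirola \cite{LP} from work of Ellia and Peskine \cite{EP}. Lemma~\ref{L4.1} is a form of a theorem of Davis \cite{Davis}. We give proofs that are valid in every characteristic.

Let $R=K[X,Y]$. Let $R_i$ be the space of forms of degree $i$, and $R_{\le i}$ the space of polynomials of degree at most $i$. Fix a finite set $Z\subset K^2$ with ideal $I$, and put $I_{\le i}=I\cap R_{\le i}$. Let $J_i\subset R_i$ be the space of the degree $i$ parts of the elements of $I_{\le i}$, and let
\[
h(i)=i+1-\dim J_i.
\]
The functions on $Z$ induced by $R_{\le i}$ form a space of dimension $h(0)+\dots+h(i)$. In particular, $\sum_{i\ge0}h(i)=|Z|$.

\begin{lem}\label{L4.1}
\begin{itemize}
\item[(i)] If $h(i)\le i$, then $h(i+1)\le h(i)$.
\item[(ii)] If $h(j)=h(j+1)=s$ with $1\le s\le j$, then some $F\in R$ of degree $s$ vanishes at all but at most $\sum_{i=s}^j(h(i)-s)$ points of $Z$.
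\end{itemize}
\end{lem}

\begin{proof}
$1^\circ$ For a nonzero subspace $V\subset R_i$, let
\[
V^+=XV+YV,\qquad V^-=\{g\in R_{i-1}:Xg,Yg\in V\}.
\]
Then $\dim V^+=2\dim V-\dim V^-$. An element of $V$ divisible by the least power of $X$ shows that $YV\not\subset XV$, so $\dim V^+\ge\dim V+1$. Since $J_i^+\subset J_{i+1}$, this proves (i).

If $\dim V^+=\dim V+1$, then $V=F_0R_d$ for some form $F_0$, where $d=\dim V-1$. This is clear for $d=0$. For $d>0$ we have $\dim V^-=d$ and $(V^-)^+\subset V$. Hence $(V^-)^+=V$, and induction applies to $V^-$.

\medskip
$2^\circ$ Assume the hypothesis of (ii). By $1^\circ$, $J_j=F_0R_d$ with $d=j-s$ and $\deg F_0=s$. For $0\le l\le d$, choose $f_l\in I_{\le j}$ with leading form $F_0X^{d-l}Y^l$. For $i\ge j$, let $W_i$ be the span of $I_{\le j}R_{\le i-j}$. Then
\[
W_{i+1}=W_i+\sum_lR_{i+1-j}f_l.
\]
Suppose that $\sum_la_lf_l$, with $a_l\in R_{i+1-j}$, has degree at most $i$. Then $\sum_la_lX^{d-l}Y^l=0$, and therefore
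\[
\sum_la_lf_l=\sum_lb_l(Yf_l-Xf_{l+1})\quad\text{with }b_l\in R_{i-j}.
\]
This lies in $W_i$, because $Yf_l-Xf_{l+1}\in I_{\le j}$. So $W_{i+1}\cap R_{\le i}=W_i$ and $\dim W_{i+1}-\dim W_i=i+2-s$.

Let $I'=\bigcup_iW_i$ be the ideal generated by $I_{\le j}$. We have shown that the codimension of $I'\cap R_{\le i}$ in $R_{\le i}$ grows by $s$ at each step from $i=j$ on. Write $I'=FI''$, where $F$ is the greatest common divisor of $I'$. Then $I''$ has finite codimension in $R$, so the growth is $\deg F$ for large $i$. Hence $\deg F=s$.

\medskip
$3^\circ$ Now $I_{\le j}=FW$ with $W\subset R_{\le d}$, and every element of $R_d$ is the degree $d$ part of an element of $W$. So the ideal generated by $W$ has codimension at most
\[
\dim R_{\le d}-\dim W=\sum_{i=s}^j(i-s+1-\dim J_i)=\sum_{i=s}^j(h(i)-s).
\]
The points of $Z$ at which $F\ne0$ are zeros of this ideal, and (ii) follows.
\end{proof}

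\begin{prop}\label{P4.2}
Let $n$ and $t\ge1$ be integers, and let $w:Z\to K^*$ satisfy
\begin{equation}\label{E4.1}
\sum_{P\in Z}w(P)g(P)=0\quad\text{for all }g\in R_{\le n}.
\end{equation}
If no nonzero polynomial of degree less than $t$ vanishes on $Z$, then $|Z|\ge t(n-t+3)$.
\end{prop}

\begin{proof}
We use induction on $t$. Put $m=n-t+3$. There is nothing to prove if $m\le0$. If $1\le m<t$, the statement for $m$ in place of $t$ gives the same bound. So let $m\ge t$.

We have $h(i)=i+1$ for $i<t$. By \eqref{E4.1}, the spaces of functions induced by $R_{\le k-1}$ and $R_{\le n+1-k}$ are orthogonal for the nondegenerate form $\sum_Pw(P)g_1(P)g_2(P)$. Their dimensions therefore add up to at most $|Z|$, that is,
\begin{equation}\label{E4.2}
\sum_{i\ge n+2-k}h(i)\ge\binom{k+1}2,\qquad 0\le k\le t.
\end{equation}

{\bf Case 1.} Assume that $h(m-1)\ge t$. By Lemma~\ref{L4.1}\,(i), $h(i)\ge t$ for $t-1\le i\le m-1$. Using \eqref{E4.2} with $k=t-1$, we get
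\[
|Z|\ge\binom t2+t(m-t+1)+\binom t2=tm.
\]

{\bf Case 2.} Assume that $h(m-1)\le t-1$. Then $h$ is nonincreasing from $m-1$ on, and $h(n+1)\ge1$ by \eqref{E4.2}. The $t$ numbers $h(m-1),\dots,h(n+1)$ lie between $1$ and $t-1$. Hence $h(j)=h(j+1)=s$ for some $m-1\le j\le n$ and $1\le s\le t-1$.

Take $F$ from Lemma~\ref{L4.1}\,(ii), and put $k=n+1-j$, so that $1\le k\le t-1$. By \eqref{E4.2}, the number of zeros of $F$ in $Z$ is at least
\[
\binom{s+1}2+s(j-s+1)+\binom{k+1}2=s(n+2-s)+\frac{(s-k)^2+s+k}2\ge s(n+3-s)\ge sm.
\]
The rest of $Z$, with the weights $wF$, satisfies the hypotheses with $n-s$ and $t-s$ in place of $n$ and $t$. By induction it has at least $(t-s)m$ points. Hence $|Z|\ge tm$.
\end{proof}

\begin{thm}\label{T4.3}
Conjecture~\ref{C1.1} holds.
\end{thm}

\begin{proof}
Let $S$ be the graph of $f$. If $a+i\le n$, then $X^af^i$ agrees on $\f_p$ with a polynomial of degree at most $p-2$, so $\sum_xx^af(x)^i=0$. Thus \eqref{E4.1} holds for $Z=S$ and $w=1$.

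Since $t\ge2$, either hypothesis on $n$ gives $n>(p-1)/t+t-3$, that is, $p\le t(n-t+3)$. If this inequality is strict, Proposition~\ref{P4.2} yields a nonzero polynomial of degree less than $t$ that vanishes on $S$. By linear algebra it can be chosen over $\f_p$. If equality holds, then $t=p$, and we can use the curve $Y=f(X)$ with $f$ reduced.
\end{proof}

\section{Facts about the Curve through $S$}\label{S5}

From here through Lemma~\ref{L7.1}, we assume that $S$ is not a line and that
\begin{equation}\label{E5.1}
M=M(S)\ge2p^{7/8}.
\end{equation}
Put $U=U(S)$ and $\theta=p/M$, so that $1<\theta\le p^{1/8}/2$. Choose a nonzero polynomial in $K[X,Y]$ of least degree $r$ that vanishes on $S$, and let $\C$ be the projective curve it defines. Then $\C$ is reduced, $r\ge2$, and $\ell_\infty$ is not a component of $\C$.

\begin{lem}\label{L5.1}
\begin{itemize}
\item[(i)] We have $p>60000$ and
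\begin{equation}\label{E5.2}
r\le1.01\,\theta,\qquad r\sqrt p\le M/50,\qquad 4r^3\le\sqrt p.
\end{equation}
\item[(ii)] Let $\Gamma$ be an irreducible component of $\C$ of degree $e$. Then at least $0.99\,eM$ points of $S$ lie on $\Gamma$ and on no other component, and $\Gamma$ is defined over $\f_p$.
\end{itemize}
\end{lem}

\begin{proof}
(i) From $\theta>1$ we get $p>256$, and so $M/\theta\ge4p^{3/4}>256$. Suppose that $r>1.01\theta$, and let $t=\lfloor1.01\theta\rfloor+1\le r$. Lemma~\ref{L3.1} and Proposition~\ref{P4.2} give
\[
p\ge t(M+2-t)>1.01\theta(M-2.01\theta)>\theta M=p,
\]
which is absurd. Hence $2\le r\le1.01\theta\le0.505\,p^{1/8}$. This forces $p>60000$, and the other two inequalities follow.

(ii) Let $G$ be the product of the equations of the other components, and let $Z=\{P\in S:G(P)\ne0\}$. When Lemma~\ref{L3.1} is applied to the multiples of $G$, only the points of $Z$ survive. So \eqref{E4.1} holds with $w=G$ and $n=M-1-(r-e)$. By the minimality of $r$, no nonzero polynomial of degree less than $e$ vanishes on $Z$. Proposition~\ref{P4.2} gives
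\[
|Z|\ge e(M+2-r)\ge0.99\,eM>e^2.
\]
By B\'ezout's theorem, $\Gamma$ coincides with its Frobenius conjugate.
\end{proof}

We now show that every component is a line. The idea is to count collinear triples consisting of a point of $S$, a direction in $U$ and a rational point of a component $\Gamma$. The permutation property gives an upper bound for this number. If $\Gamma$ is not a line, Weil's theorem gives a larger value. The technique for the second count, Cauchy--Schwarz followed by the irreducibility of a fiber product, is familiar from work on expanding polynomials; see Tao \cite{Tao}.

Suppose then that $\Gamma$ is a component of degree $e\ge2$. Let $\nu:\X\to\Gamma$ be its normalization, which has genus $g\le(e-1)(e-2)/2$. For a point $B$ of the projective plane over $K$, let $m_B\le e-1$ be the multiplicity of $\Gamma$ at $B$. Let $E_B$ be the common part of the divisors $\nu^*L$, where $L$ runs over the lines through $B$; it has degree $m_B$. Projection from $B$ is a morphism $\X\to\mathbb P^1$ of degree $e-m_B$, with fibers $\nu^*L-E_B$. It is separable and tame because $e<p$. By the Riemann--Hurwitz formula it has at most $e^2-e-2m_B$ branch points.

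Let $z\in\ell_\infty(K)$. Call a line $L\ne\ell_\infty$ through $z$ {\it special} if $\nu^*L-E_z$ is not reduced or meets the support of $E_z$. There are at most $e^2$ special lines through $z$.

For $P\in S$, let $\varphi_P:\X\to\ell_\infty$ be the projection from $P$. Let $s_P(z)$ be the sum of the ramification indices of $\varphi_P$ at the {\it ramified} points above $z$. The fiber above $z$ is bounded by $\nu^*L$, where $L$ is the line $Pz$. Hence
\begin{equation}\label{E5.3}
s_P(z)\le m_z\quad\text{if $Pz$ is not special}.
\end{equation}
Note also that $\sum_{z\in\ell_\infty(K)}m_z\le e$.

Let $Z_\infty=\C(K)\cap\ell_\infty$, a set of at most $r$ points. Call an ordered pair $(P,P')\in S^2$ {\it good} if
\begin{itemize}
\item[(a)] $P$ is a nonsingular point of $\C$;
\item[(b)] for each $z\in Z_\infty$, the line $Pz$ is not special or is a component of $\C$;
\item[(c)] every common branch point of $\varphi_P$ and $\varphi_{P'}$ lies in $Z_\infty$.
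\end{itemize}
Finally, let $n_P(z)$ be the number of $Q\in\X(\f_p)$ with $\varphi_P(Q)=z$, and put
\[
\Phi(P,P')=\sum_{z\in\ell_\infty(\f_p)}(n_P(z)-1)(n_{P'}(z)-1).
\]

\begin{lem}\label{L5.2}
\begin{itemize}
\item[(i)] At most $2pe^2r^3$ pairs are not good.
\item[(ii)] $|\Phi(P,P')|\le2ep$ for all pairs.
\item[(iii)] $|\Phi(P,P')|\le2e^3\sqrt p$ for all good pairs.
\end{itemize}
\end{lem}

\begin{proof}
(i) A line that is not a component of $\C$ contains at most $r$ points of $S$. So (a) or (b) fails for at most $r^2/2+e^2r^2$ points $P$.

Fix $P$. There are at most $e^2$ branch points $z\notin Z_\infty$ of $\varphi_P$. If such a point $z$ is also a branch point of $\varphi_{P'}$, then $P'z$ is special by \eqref{E5.3}, and it is not a component of $\C$. So (c) fails for at most $e^4r$ points $P'$. Since $2\le e\le r$, we have $r^2/2+e^2r^2+e^4r\le2e^2r^3$.

\medskip
(ii) By Fact~\ref{F1.4} and \eqref{E5.2},
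\begin{equation}\label{E5.4}
|\X(\f_p)|\le p+e^2\sqrt p\le2p.
\end{equation}
As $n_P(z)\le e$, we get $\Phi(P,P)\le(e-2)|\X(\f_p)|+p+1\le2ep$. Now use the Cauchy--Schwarz inequality.

\medskip
(iii) Let $d$ and $d'$ be the degrees of $\varphi_P$ and $\varphi_{P'}$. Let $\Y\subset\X\times\X$ be the fiber product of these two maps.

\medskip
$1^\circ$ We claim that $\Y$ is geometrically integral. The two maps define extensions $F$ and $F'$ of the function field $K(\ell_\infty)$, which we embed in a separable closure. Let $\Omega$ be the Galois closure of $F'$. It suffices to show that $F\cap\Omega=K(\ell_\infty)$. For then $F$ and $F'$ are linearly disjoint, and $\Y$ is finite and flat over $\ell_\infty$ with integral generic fiber.

Suppose that $F\cap\Omega$ has degree $\kappa\ge2$. Then $\varphi_P$ factors through a tame cover $\psi$ of $\ell_\infty$ of degree $\kappa$. By (c), all branch points of $\psi$ lie in $Z_\infty$. Let $\rho(z)=\kappa-|\psi^{-1}(z)|\le\kappa-1$. The Riemann--Hurwitz formula gives
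\begin{equation}\label{E5.5}
\sum_z\rho(z)\ge2\kappa-2.
\end{equation}
Every point of $\X$ above a ramified point of $\psi$ is ramified for $\varphi_P$. Hence
\begin{equation}\label{E5.6}
\rho(z)\le\frac{\kappa\,s_P(z)}d-1\quad\text{whenever }\rho(z)>0.
\end{equation}

{\bf Case 1.} Assume that the component through $P$ is not a line. Then $d\ge e-1$ by (a), and \eqref{E5.3} applies to all $z\in Z_\infty$ by (b). By \eqref{E5.5}, $\psi$ has at least two branch points. So \eqref{E5.5} and \eqref{E5.6} give $2\kappa-2\le\kappa e/d-2$. Thus $2d\le e\le d+1$ and $d=1$, contrary to $d\ge\kappa\ge2$.

\medskip
{\bf Case 2.} Assume that the component through $P$ is a line, with direction $z_0$. Then $d=e$, and \eqref{E5.3} applies to all $z\in Z_\infty\setminus\{z_0\}$. Let $z_1,\dots,z_b$ be the branch points of $\psi$ other than $z_0$. Since $\rho(z_0)\le\kappa-1$, we get $b\ge1$ and
\[
\kappa-1\le\frac\kappa e(m_{z_1}+\dots+m_{z_b})-b.
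\]
The sum of the multiplicities is at most $e$, so $b=1$ and $m_{z_1}=e$. This is impossible, and the claim follows.

\medskip
$2^\circ$ The divisor $\Y$ is the pullback of the diagonal of $\ell_\infty\times\ell_\infty$, so its self-intersection is $2dd'$. By adjunction, its arithmetic genus is $\pi=1+dd'+(g-1)(d+d')$, and hence $\pi+2g\le e^3$. Since
\[
\Phi(P,P')=\bigl(|\Y(\f_p)|-p-1\bigr)-2\bigl(|\X(\f_p)|-p-1\bigr),
\]
Fact~\ref{F1.4} gives the bound.
\end{proof}

\begin{thm}\label{T5.3}
Under the assumption \eqref{E5.1}, $\C$ is a union of $r$ lines defined over $\f_p$.
\end{thm}

\begin{proof}
Suppose that a component $\Gamma$ has degree $e\ge2$, and keep the notation above. Let $U'=U\setminus Z_\infty$ and $M'=|U'|\ge0.99M$. Let $\sigma$ be the number of $Q\in\X(\f_p)$ with $\nu(Q)\in S$. The curve $\Gamma$ has fewer than $e^2/2$ singular points, so Lemma~\ref{L5.1} gives $\sigma\ge0.98\,eM$. Put
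\[
T=\sum_{P\in S}\sum_{u\in U'}n_P(u).
\]

We count the contribution of each $Q\in\X(\f_p)$ to $T$. If $\nu(Q)\in\ell_\infty$, it is $0$. If $\nu(Q)$ is an affine point outside $S$, it is $M'$, because every line with direction in $U'$ contains exactly one point of $S$. If $\nu(Q)\in S$, then only $P=\nu(Q)$ can contribute, so the contribution is at most $1$. Therefore $T\le M'(|\X(\f_p)|-\sigma)+\sigma$. By \eqref{E5.4} and \eqref{E5.2},
\begin{equation}\label{E5.7}
M'p-T\ge(M'-1)\sigma-M'e^2\sqrt p\ge0.95\,M'eM.
\end{equation}

On the other hand, the Cauchy--Schwarz inequality and Lemma~\ref{L5.2} give
\begin{equation}\label{E5.8}
\begin{split}
(M'p-T)^2&\le M'\sum_{z\in\ell_\infty(\f_p)}\Bigl(\sum_{P\in S}(n_P(z)-1)\Bigr)^2=M'\sum_{P,P'\in S}\Phi(P,P')\\
&\le M'\bigl(2e^3p^{5/2}+4e^3r^3p^2\bigr)\le3M'e^3p^{5/2}.
\end{split}
\end{equation}
From \eqref{E5.7} and \eqref{E5.8} we get $0.89M^3\le3ep^{5/2}$. Since $e\le1.01p/M$, it follows that $M^4<4p^{7/2}$, which contradicts \eqref{E5.1}.
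\end{proof}

\section{The Lines Are Concurrent}

Let $\ell_1,\dots,\ell_r$ be the components of $\C$. Projecting $S\cap\ell_j$ to $\ell_1$ along the directions in $U$ produces a function on $\ell_1$ that is a convolution centered at $\ell_1\cap\ell_j$. Functions with different centers are nearly independent. This is incompatible with the fact that their sum takes only the values $0$ and $1$.

\begin{thm}\label{T6.1}
Under the assumption \eqref{E5.1}, the lines $\ell_1,\dots,\ell_r$ pass through a common point of $S$.
\end{thm}

\begin{proof}
Let $S_j=(S\cap\ell_j)\setminus(\ell_1\cup\dots\cup\ell_{j-1})$. These sets partition $S$, and $|S_j|\ge0.99M$ by Lemma~\ref{L5.1}. In particular, no $\ell_j$ has its direction in $U$. We identify the affine part of $\ell_1$ with $\f_p$, and we write $\E$ for the average over $\f_p$. For $j\ge2$, let $o_j\in\f_p\cup\{\infty\}$ be the point $\ell_1\cap\ell_j$.

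\medskip
$1^\circ$ For $j\ge2$ and $a\in\f_p$, let $\phi_j(a)$ be the proportion of $u\in U$ for which the line through $a$ with direction $u$ meets $S_j$. Each of these lines contains exactly one point of $S$. Hence
\begin{equation}\label{E6.1}
\sum_{j\ge2}\phi_j=1-1_{S_1},\qquad\phi_j\ge0,\qquad\E\phi_j=|S_j|/p.
\end{equation}

By a {\it basic function with center} $o\in\f_p$ we mean $a\mapsto\chi(a-o)$, where $\chi$ is a multiplicative character. A basic function with center $\infty$ is an additive character. A product of basic functions with the same center is again one.

If $o_j\ne\infty$, choose an affine coordinate $b$ on $\ell_j$ that vanishes at $\ell_1\cap\ell_j$. Then $S_j\subset\f_p^*$, and projection along $u$ is $b\mapsto o_j+\kappa(u)b$, where $\kappa:U\to\f_p^*$ is injective. If $o_j=\infty$, then in a suitable coordinate the projection is $b\mapsto b+\kappa(u)$, where $\kappa:U\to\f_p$ is injective. In either case $M\phi_j$ is the convolution of the indicator functions of two sets of sizes $M$ and $|S_j|$. By Parseval's identity and the Cauchy--Schwarz inequality, $\phi_j$ is a linear combination of basic functions with center $o_j$, and the absolute values of its coefficients have sum at most
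\begin{equation}\label{E6.2}
\sqrt{|S_j|/M}\le1.01|S_j|/M=\tau\,\E\phi_j,\qquad\text{where }\tau=1.01\theta.
\end{equation}

\medskip
$2^\circ$ We claim that all the $o_j$ are equal. Suppose not. Then $\tau\ge r\ge3$. Put
\[
F=\sum_{o_j=o_2}\phi_j,\qquad G=\sum_{o_j\ne o_2}\phi_j,\qquad x=\E F>0,\qquad y=\E G>0.
\]

Let $f$ be a basic function with center $o_2$, and let $g$ be a product of at most two basic functions with other centers. Then
\[
|\E(fg)-\E f\,\E g|\le\eta,\qquad\text{where }\eta=3/\sqrt p.
\]
Indeed, if the character in $f$ is nontrivial, then $\E f=0$ and Fact~\ref{F1.3} applies. If it is trivial, the left side is at most $2/p$. In view of \eqref{E6.2}, we obtain
\begin{align*}
\E(FG)&=xy+\epsilon_0,&|\epsilon_0|&\le\eta\tau^2xy,\\
\E(F^2G)&=y\,\E(F^2)+\epsilon_1,&|\epsilon_1|&\le\eta\tau^3x^2y,\\
\E(FG^2)&=x\,\E(G^2)+\epsilon_2,&|\epsilon_2|&\le\eta\tau^3xy^2.
\end{align*}

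By \eqref{E6.1}, $F(F+G)=F$ and $G(F+G)=G$. Therefore
\[
\E(F^2)=x-\E(FG),\qquad\E(G^2)=y-\E(FG),\qquad\E(FG)=\E(F^2G)+\E(FG^2).
\]
Substitution gives
\[
xy(1-x-y)=(1+x+y)\epsilon_0-\epsilon_1-\epsilon_2.
\]
Since $1-x-y=|S_1|/p\ge0.99/\theta$, it follows that
\[
\frac{0.99}\theta\le\eta\tau^2(2+\tau)\le\frac{5\tau^3}{\sqrt p}.
\]
Thus $\theta^4>0.19\sqrt p$, whereas $\theta^4\le\sqrt p/16$ by \eqref{E5.1}. The claim follows, and all the lines pass through one point $O$.

\medskip
$3^\circ$ Suppose that $O\in\ell_\infty$. Choose coordinates in which $\ell_j$ is the line $Y=y_j$, and apply Lemma~\ref{L3.1} to $h=\prod_{j\ge2}(Y-y_j)$. Only $\ell_1$ survives, so $|S_1|\prod_{j\ge2}(y_1-y_j)=0$ in $\f_p$. This is false because $0<|S_1|<p$.

Hence $O$ is an affine point. A line through $O$ with direction in $U$ contains a point of $S$ and meets $\C$ only at $O$. So $O\in S$.
\end{proof}

\section{Solution of Problem~\ref{P1.2}}

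By Theorem~\ref{T6.1}, after a translation $S$ has the form \eqref{E1.1} with nonempty sets $A_i\subset\f_p^*$. It remains to find the structure of these sets. For a complex multiplicative character $\chi$, put
\[
c_i(\chi)=\sum_{a\in A_i}\chi(a).
\]
These numbers are lifts of the power sums of $A_i$ to characteristic zero, and the lift allows us to change the exponent by a Galois automorphism. The device of normalizing a cyclotomic relation before reducing it is also used in Frenkel's proof \cite{Frenkel} of Chebotarev's theorem on roots of unity.

\begin{lem}\label{L7.1}
If $c_i(\chi)\ne0$ for some $i$, then $\chi$ has order at most $(p-1)/M$.
\end{lem}

\begin{proof}
Let $\chi$ have order $(p-1)/g$, and suppose that $g<M$.

\medskip
$1^\circ$ There is an integer $k$ with
\begin{equation}\label{E7.1}
\gcd(k,p-1)=g,\qquad r-1\le k<M.
\end{equation}
If $g\ge r-1$, take $k=g$. Otherwise use Bertrand's postulate to find two primes in $(\sqrt p,4\sqrt p\,]$. One of them, say $j$, does not divide $p-1$. By \eqref{E5.2}, $k=gj$ satisfies \eqref{E7.1}.

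\medskip
$2^\circ$ Let $\mathfrak p$ be a prime above $p$ in the field of $(p-1)$st roots of unity. Its residue field is $\f_p$. Let $\omega$ be the character with $\omega(a)\equiv a\pmod{\mathfrak p}$. The characters $\omega^k$ and $\chi$ have the same order, so they are Galois conjugate. Hence the $c_i(\omega^k)$ are not all zero.

If $\lambda$ belongs to $U$, then the sets $\lambda(v_i)A_i$ partition $\f_p^*$. Since $\omega^k$ is nontrivial,
\[
\sum_{i=1}^rc_i(\omega^k)\,\omega^k(\lambda(v_i))=0.
\]
Divide by a coefficient of least $\mathfrak p$-adic valuation and reduce modulo $\mathfrak p$. We get $\bar c_1,\dots,\bar c_r\in\f_p$, not all zero and independent of $\lambda$, such that $\sum_i\bar c_i\lambda(v_i)^k=0$. This holds for $M>k$ pairwise nonproportional forms $\lambda$, contrary to Lemma~\ref{L3.2}.
\end{proof}

\begin{thm}\label{T7.2}
Let $S\subset\f_p^2$ be a set of $p$ points that is not a line. Suppose that $M=M(S)\ge2p^{7/8}$, and put $D=\lfloor(p-1)/M\rfloor$. Then $S$ is a Megyesi set of type $(r,m)$ with
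\[
r\le D,\qquad m\mid\operatorname{lcm}(1,\dots,D).
\]
Moreover, in \eqref{E1.1} each $A_i$ has at least $M$ elements, and its indicator function is a linear combination of multiplicative characters of order at most $D$.
\end{thm}

\begin{proof}
We have $1_{A_i}=(p-1)^{-1}\sum_\chi c_i(\chi)\bar\chi$, so the last assertion is Lemma~\ref{L7.1}. Let $m$ be the least common multiple of the orders of the characters that occur for some $i$. Then $m\mid p-1$, and each $A_i$ is a union of cosets of $H_m$.

For $1\le k<M$, the character $\omega^k$ has order greater than $(p-1)/M$. Hence $c_i(\omega^k)=0$, and so $\sum_{a\in A_i}a^k=0$ in $\f_p$. If $|A_i|<M$, fix $a_0\in A_i$ and sum the polynomial $X\prod_{a\in A_i\setminus\{a_0\}}(X-a)$ over $A_i$. The sum is zero, yet it has exactly one nonzero term. So $|A_i|\ge M$ for all $i$, and $r\le D$.
\end{proof}

\begin{cor}\label{C7.3}
Let $f\in\f_p[X]$ have degree at most $p-1$. Suppose that $f(X)+cX$ is a PP of $\f_p$ for exactly $M-1$ elements $c\in\f_p$, where $M\ge2p^{7/8}$. Then either $\deg f\le1$, or there is an $a\in\f_p$ such that
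\[
f(X+a)-f(a)=\sum_{\substack{0\le k\le p-2\\ \gcd(k,p-1)\ge M}}b_kX^{k+1},\qquad b_k\in\f_p.
\]
\end{cor}

\begin{proof}
Apply Theorem~\ref{T7.2} to the graph of $f$. Let $(a,f(a))$ be the common point of the lines, and take $v_i=(1,s_i)$. Then $f(x+a)-f(a)=x\sum_is_i1_{A_i}(x)$ for $x\in\f_p$. Now reduce the character expansion of $1_{A_i}$ modulo $\mathfrak p$.
\end{proof}

Conversely, the number of directions of a Megyesi set is governed by a finite tiling problem. For the set \eqref{E1.1}, let $\delta$ be the probability that $x_1A_1,\dots,x_rA_r$ partition $\f_p^*$ when $x_1,\dots,x_r\in\f_p^*$ are uniform and independent. It depends only on the images of the $A_i$ in the cyclic group $\f_p^*/H_m$ of order $m$. Estimates of the following kind appear in \cite{HM}.

\begin{lem}\label{L7.4}
A Megyesi set $S$ of type $(r,m)$ satisfies
\[
|M(S)-\delta p|\le(r-1)m^{(r-1)/2}\sqrt p.
\]
\end{lem}

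\begin{proof}
A form $\lambda$ belongs to $U(S)$ if and only if the sets $\lambda(v_i)A_i$ partition $\f_p^*$. Normalize $\lambda(v_1)=1$ and put $c=\lambda(v_2)$. For $i\ge2$ we have $\lambda(v_i)=\beta_i(c-o_i)$, where $\beta_i\ne0$ and the $o_i$ are distinct.

The indicator function of the partition property is a function on $(\f_p^*/H_m)^{r-1}$ with mean $\delta$. The absolute values of its Fourier coefficients have sum at most $m^{(r-1)/2}$. Expand it and sum over $c\in\f_p$. The trivial character contributes $\delta(p-r+1)$, and Fact~\ref{F1.3} bounds each of the other character sums by $(r-1)\sqrt p$.
\end{proof}

\begin{cor}\label{C7.5}
Let $\varepsilon>0$ and $p\ge(2/\varepsilon)^8$. Every set $S$ with $M(S)\ge\varepsilon p$ is a line or a Megyesi set of type $(r,m)$ with $r\le1/\varepsilon$ and $m\mid\operatorname{lcm}(1,\dots,\lfloor1/\varepsilon\rfloor)$. Consequently $M(S)=\delta p+O_\varepsilon(\sqrt p)$, where $\delta$ lies in a finite set of rational numbers depending only on $\varepsilon$.
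\end{cor}

\begin{proof}
Combine Theorem~\ref{T7.2} and Lemma~\ref{L7.4}. For a line, take $\delta=1$.
\end{proof}

This answers Problem~\ref{P1.2}. The primes $p<(2/\varepsilon)^8$ cause no exception, since any set of $p$ points that is not a line is trivially a Megyesi set with $r\le m=p-1$. We finish with the cases that come right after Theorem~\ref{T2.1}.

\begin{cor}\label{C7.6}
Let $p\ge10^8$. If $S$ is not a line and $M(S)>(p-1)/5$, then $S$ is affinely equivalent to one of the following sets.
\begin{itemize}
\item[(i)] $\{0\}\cup\{(a,0):a\in A\}\cup\{(0,a):a\in\f_p^*\setminus A\}$, where the stabilizer of $A\subset\f_p^*$ has index $d\in\{2,3,4\}$ in $\f_p^*$. Here $M(S)=(p-1)/d$.
\item[(ii)] $\{0\}\cup H_3v_1\cup H_3v_2\cup H_3v_3$, where $p\equiv1\pmod3$ and the $v_i$ are pairwise linearly independent. Here $|M(S)-2p/9|\le6\sqrt p$.
\end{itemize}
\end{cor}

\begin{proof}
We have $M(S)\ge p/5\ge2p^{7/8}$, so Theorem~\ref{T7.2} applies with $D\le4$. Hence $1_{A_i}$ is the sum of a function of the class modulo fourth powers and a function of the class modulo cubes. These two classes vary independently. If both functions were nonconstant, their sum would take at least three values. So $A_i$ is defined by just one of the two classes.

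Nonempty sets of the two different kinds always intersect, whereas suitable multiples of the $A_i$ are disjoint. Therefore all the $A_i$ are of the same kind, and we may take $m\in\{2,3,4\}$.

If $r=2$, rescale $v_1$ and $v_2$ so that $A_2=\f_p^*\setminus A_1$, and use them as a basis. The form $X+cY$ belongs to $U(S)$ if and only if $cA_2=A_2$. This gives (i). If $r=m=3$, then $\delta=2/9$, and we get (ii) from Lemma~\ref{L7.4}. The remaining types are $(3,4)$ and $(4,4)$, for which $\delta=1/8$ and $\delta=3/32$. For these, Lemma~\ref{L7.4} gives $M(S)\le p/8+24\sqrt p<p/5$.
\end{proof}

The bound on the orders of the characters in Theorem~\ref{T7.2} is attained: the two-line set with $A=H_d$ has $M(S)=(p-1)/d$ and involves a character of order $d$. We do not claim that the exponent $7/8$ is best possible. Proposition~\ref{P4.2} already places $S$ on a curve of degree $O(p/M)$ when $M$ exceeds about $2\sqrt p$, and we do not know whether Theorem~\ref{T7.2} extends to that range.

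\end{document}
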